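\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}

\title{A GUE Limit Theorem for Entanglement in Random Clifford Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the entanglement produced by a one-dimensional circuit of random Clifford gates has GUE Tracy--Widom fluctuations in a window behind the butterfly front. The local dimension is any fixed prime, so qubits are included. We also prove that the entanglement line tension leaves its lower bound tangentially at the butterfly velocity, and we compute its curvature there.
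\end{abstract}
\maketitle

\section{Introduction}

Circuits of random local gates have become the standard model of chaotic quantum dynamics (see e.g.\ \cite{FKNV}). A central prediction about them is due to Nahum, Ruhman, Vijay and Haah \cite{NRVH}: in one dimension, entanglement entropy should grow like an interface in the Kardar--Parisi--Zhang class, with cube root fluctuations and Tracy--Widom limit laws. They derived this for infinite local dimension, and tested the exponents numerically on Clifford circuits of qubits. To our knowledge, no such limit law has been proved for uniform Clifford gates at a fixed local dimension. This paper proves one, by the method that Baik and Suidan \cite{BS} used for last passage percolation in thin rectangles.

Fix a prime $q$ and place a $q$-level system at each site of $\ZZ$. Up to phases, the Pauli operators at $x$ form a symplectic plane $V_x\cong\FF_q^2$, and the Pauli strings of finite support form the space $V=\bigoplus_xV_x$. A uniformly chosen Clifford gate on the sites $x,x+1$ acts by conjugation as a uniform element of $Sp(V_x\oplus V_{x+1})$. In the \emph{brickwork circuit}, independent uniform gates are applied between times $t$ and $t+1$ to all pairs $(x,x+1)$ with $x\equiv t \pmod 2$. Let $\Phi_t:V\to V$ be the action of the first $t$ layers. Write $V_{\le x}=\bigoplus_{z\le x}V_z$, let $\Pi_{>x}$ be the projection onto the sites to the right of $x$, and set
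\begin{equation}
v_B=\frac{q^2-1}{q^2+1},\qquad \sigma^2=1-v_B^2,\qquad \gamma^2=\frac{q-1}{q+1}\,\sigma^2 .
\end{equation}
The number $v_B$ is known as the butterfly velocity. The main result is the following.

\begin{theorem}\label{main}
Let $W=\bigoplus_{z\le0}W_z$, where each $W_z$ is a nonzero subspace of $V_z$, and let
\begin{equation}
N(x,t)=\dim \Pi_{>x}\Phi_tW .
\end{equation}
Suppose that $t\to\infty$ and that the integers $x=x(t)$ satisfy
\begin{equation}\label{window}
\frac{v_Bt-x}{\sqrt t}\to+\infty,\qquad v_Bt-x=O(t^\alpha)\quad\text{for some }\alpha<\tfrac7{11}.
\end{equation}
Then, with $\kappa=(v_Bt-x)^2/(4\gamma^2t)$,
\begin{equation}
\frac{\kappa-N(x,t)}{\kappa^{1/3}}\Longrightarrow F_{GUE}.
\end{equation}
\end{theorem}

Here $F_{GUE}$ is the Tracy--Widom distribution \cite{TW}. If $\xi_{\max}(k)$ is the largest of $k$ points with joint density proportional to $\prod_{i<j}(\xi_i-\xi_j)^2\prod_je^{-\xi_j^2/2}$, then
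\begin{equation}\label{gue}
k^{1/6}\bigl(\xi_{\max}(k)-2\sqrt k\bigr)\Longrightarrow F_{GUE}\qquad\text{as }k\to\infty .
\end{equation}

The rank $N(x,t)$ measures entanglement. Restrict the circuit to the sites $-L,\dots,L$, where $L>|x|+2t$, and take entropies to the base $q$. To define the \emph{operator entanglement} $S^{op}(x,t)$, entangle each site maximally with a twin and run the circuit on the original sites. Then $S^{op}(x,t)$ is the entropy of the twins of the sites $\le0$ together with the original sites $\le x$. For a second example, start the sites $\le0$ in the state $|0\rangle$ and the other sites in the maximally mixed state, and let $S^{st}(x,t)$ be the entropy of the sites $\le x$ at time $t$. Neither quantity depends on $L$, or on the choice between the von Neumann and R\'enyi entropies.

\begin{corollary}\label{ent}
Let $S$ be $S^{op}$ or $S^{st}$. Under \eqref{window}, for every real $w$,
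\begin{equation}
\lim_{t\to\infty}\PP\Bigl(\frac{x+\kappa-S(x,t)}{\kappa^{1/3}}\le w\Bigr)=F_{GUE}(w).
\end{equation}
For qubits, $v_B=\frac35$ and $\kappa=\frac{75}{64}(\frac35t-x)^2/t$.
\end{corollary}

The corollary does not settle the prediction of \cite{NRVH} in full. That prediction also covers $x=vt$ with $|v|<v_B$ fixed, other initial states, and Haar distributed gates. None of these cases is treated here, and we do not expect the exponent $\frac7{11}$ to have any meaning for the model.

Earlier exact results at finite $q$ concern averages. Nahum, Vijay and Haah \cite{NVH} and von Keyserlingk, Rakovszky, Pollmann and Sondhi \cite{KRPS} showed that the right end of a single Pauli string moves as a random walk with velocity $v_B$ and variance $\sigma^2$, and they computed the mean purity. Zhou and Nahum \cite{ZN} studied the entropy itself, for Haar gates, by replicas and an expansion in $1/q$. Even the growth rate
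\begin{equation}\label{tension}
\cE(v)=\lim_{t\to\infty}t^{-1}S^{op}(\lfloor vt\rfloor,t),
\end{equation}
called the \emph{line tension}, has no known formula. Jonay, Huse and Nahum \cite{JHN} argued on physical grounds that $\cE(v)\ge v$, $\cE(v_B)=v_B$ and $\cE'(v_B)=1$. The next theorem proves these relations for Clifford circuits and supplies the following term.

\begin{theorem}\label{curv}
The limit \eqref{tension} exists in $L^1$ and is deterministic. It satisfies $\cE(v)=v$ for $v\ge v_B$ and $\cE(v)>v$ for $v<v_B$. As $\epsilon=v_B-v\downarrow0$,
\begin{equation}
\cE(v)=v+\frac{\epsilon^2}{4\gamma^2}+O\bigl(\epsilon^{5/2}\log(1/\epsilon)\bigr).
\end{equation}
\end{theorem}

The line tension obtained from the mean purity \cite{JHN,ZN} has $1/(2\sigma^2\log q)$ in place of $1/(4\gamma^2)$. This is strictly smaller, because $\log q>2(q-1)/(q+1)$. Thus the mean purity does not give the typical entanglement, even close to the front.

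\bigskip

The idea of \cite{BS}, found independently by Bodineau and Martin \cite{BM}, is to couple each of $k$ random walks to a Brownian motion and to use the Lipschitz continuity of the last passage time. The error is then polynomial, so $k$ may grow with the length of the walks, and an exact formula for the Brownian problem can be applied.

In a circuit, the role of the walks is played by the right ends of an echelon basis of $\Phi_tW$. These particles move independently when they are apart. When they meet, their motion depends on algebraic data that their positions do not record. A counting identity shows, however, that whatever these data are, a collision pushes one particle forward and the next one backward in the mean ratio $1:q$. The particles therefore almost solve an oblique reflection problem driven by martingales. We show that the solution of this problem is Lipschitz, with a constant independent of $k$, for a seminorm defined by last passage times. The Skorohod embedding then replaces the martingales by Brownian motions. The resulting Brownian system is also a limit of the asymmetric simple exclusion process (ASEP), and this identifies its fluctuations.

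\medskip
\noindent{\bf Note.} The description of a stabilizer state by the endpoints of its generators, and the heuristic comparison of these endpoints with an exclusion process, come from \cite{NRVH}. The counting identity \eqref{count} is the purity calculation of \cite{NVH,KRPS} applied to a subspace, and it is analogous to G\"artner's transform \cite{Gartner}. Oblique reflection and its least element description are classical \cite{HR,CY}. Brownian particles with asymmetric collisions, and their relation to exclusion processes, were studied by Karatzas, Pal and Shkolnikov \cite{KPS}. Sasamoto and Spohn \cite{SS} proved a Tracy--Widom limit for them with Poisson initial data on a half-line. The exact formula used below is due to Borodin and Olshanski \cite{BO}, and the way of extracting a limit law from it follows \cite{Borodin,BO}.

\section{Proofs}

The proof of Theorem~\ref{main} has four steps: the construction of the particles, the Lipschitz bound, the coupling, and the analysis of the Brownian system. The proofs of Corollary~\ref{ent} and Theorem~\ref{curv} come last.

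Put $p=1/(q^2+1)$, so that $v_B=1-2p$ and $\sigma^2=4p(1-p)$, and write $\Delta f(t)=f(t+1)-f(t)$. In the first and third steps $\tau=1/q$. In the second and fourth steps $\tau$ is any number in $[0,1)$, with $0^0=1$. The positive constants $c,C$ depend only on $q$ or $\tau$.

\medskip
\noindent{\bf The particles.}
Let $W(t)=\Phi_tW$, which is contained in $V_{\le t}$. Then
$N(x,t)=\dim\bigl(W(t)/(W(t)\cap V_{\le x})\bigr)$ is finite and tends to infinity as $x\to-\infty$. Moreover $0\le N(x-1,t)-N(x,t)\le2$. Define positions $r_1(t)\ge r_2(t)\ge\cdots$ by
\[
r_j(t)>x\iff N(x,t)\ge j .
\]

Consider the gate $A$ applied at time $t$ to the pair $(x,x+1)$. Let $U$ be the projection of $W(t)\cap V_{\le x+1}$ to $V_x\oplus V_{x+1}$. Its dimension $n$ is the number of particles on the pair. The layer containing $A$ maps each of $V_{\le x-1}$ and $V_{\le x+1}$ onto itself. Hence the same $n$ particles occupy the pair at time $t+1$, and the number of them at $x$ is
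\[
m=\dim(AU\cap V_x).
\]
The law of $m$ is not a function of $n$. For instance, a plane $U$ can be mapped onto $V_x$ only if it is not isotropic.

Let $g_j(t)$ be the midpoint of the pair, among those acted on at time $t$, that contains $r_j(t)$. Define the \emph{lag} $y_j(t)=v_Bt-g_j(t)$. Let $\eta_j(t)$ be $1$ if particle $j$ leaves its gate by the left site and $0$ otherwise. Then
\begin{equation}\label{lags}
\Delta y_j=2(\eta_j-p),\qquad y_j\le y_{j+1},\qquad |y_j(0)|\le j,\qquad y_{j+1}(0)-y_j(0)\le2 .
\end{equation}
The last two bounds hold because initially each site $z\le0$ carries one or two particles. Since $|r_j-g_j|=\frac12$,
\begin{equation}\label{invert}
\{y_k(t)<v_Bt-x-1\}\subset\{N(x,t)\ge k\}\subset\{y_k(t)<v_Bt-x+1\}.
\end{equation}
Let $\cF_t$ be generated by the first $t$ layers, and define martingales by $M_j(0)=0$ and $\Delta M_j(t)=2(\eta_j(t)-\EE[\eta_j(t)|\cF_t])$.

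\begin{lemma}\label{push}
If particle $j$ is alone in its gate at time $t$, then $\EE[\eta_j(t)|\cF_t]=p$. There are processes $P_j$ with $P_j(0)=0$ and $P_0\equiv0$ such that
\begin{equation}\label{decomp}
y_j-y_j(0)=M_j+P_{j-1}-\tau P_j,\qquad j\ge1 .
\end{equation}
For $j\ge1$, the increment $\Delta P_j(t)$ lies in $[c,C]$ if particles $j$ and $j+1$ share a gate at time $t$, and is zero otherwise.
\end{lemma}

\begin{proof}
Condition on $\cF_t$, so that $U$ is fixed and $A$ is uniform. For $u\ne0$ the vector $Au$ is uniform among nonzero vectors, so it lies in $V_x$ with probability $(q^2-1)/(q^4-1)=p$. Counting the nonzero vectors of $AU\cap V_x$ gives
\begin{equation}\label{count}
\EE[q^m-1]=(q^n-1)p .
\end{equation}
Number the particles of the gate $1,\dots,n$ in the order of their labels. The $i$th one goes left with probability $p_i=\PP(m\ge n-i+1)$, and $p_1\le\dots\le p_n$. Since
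$q^m-1=(q-1)\sum_{i=1}^nq^{n-i}\one\{m\ge n-i+1\}$, equation \eqref{count} says that
\begin{equation}\label{balance}
\sum_{i=1}^n\tau^i(p_i-p)=0 .
\end{equation}
For $n=1$ this is the first assertion.

Let $n\ge2$ and take linearly independent $u,u'\in U$. By Witt's theorem, $(u,u')$ can be mapped to any independent pair with the same symplectic product. In particular it can be mapped to a pair whose first vector is in $V_x$ and whose second is not. Hence $p_1=\PP(AU\subset V_x)<\PP(Au\in V_x)=p$.

For $0\le i\le n$ put
\[
a_i=-2\sum_{l=1}^i\tau^{l-i-1}(p_l-p).
\]
Then $a_0=a_n=0$ and $a_{i-1}-\tau a_i=2(p_i-p)$. Also $a_i>0$ for $0<i<n$. Indeed, if $p_i\le p$, all terms of the sum are nonpositive and the first is negative. If $p_i>p$, all terms of \eqref{balance} after the $i$th are positive. There are finitely many possible $U$, so these $a_i$ lie in an interval $[c,C]$.

Set $\Delta P_j(t)=a_i$ when particle $j$ is the $i$th of its gate. Then $\EE[\Delta y_j|\cF_t]=\Delta P_{j-1}-\tau\Delta P_j$, which gives \eqref{decomp}.
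\end{proof}

\medskip
\noindent{\bf The Lipschitz bound.}
Fix $T>0$, and let $F=(F_j)_{j\ge1}$ be bounded functions on $[0,T]$ with $F_j(0)=0$. A \emph{path with $j$ rows} is a sequence $\pi=(0=t_0\le t_1\le\dots\le t_j=T)$, and its weight is $F(\pi)=\sum_{i=1}^j(F_i(t_i)-F_i(t_{i-1}))$. Define the seminorms
\begin{equation}
[F]_j=\sup_{\pi\text{ with $j$ rows}}|F(\pi)|,\qquad \|F\|_k=\sum_{i\ge0}\tau^i[F]_{k+1+i}.
\end{equation}
Both are nondecreasing in their index, and
\begin{equation}\label{crude}
|F_j(T)|\le[F]_j\le2\sum_{i\le j}\sup_t|F_i(t)| .
\end{equation}
Call $F$ an \emph{input} if $\|F\|_k<\infty$ for all $k$. Let $G_j(t)$ be the supremum of the weights of the paths with $j$ rows that end at time $t$ instead of $T$. This is the last passage functional of \cite{BS}.

A family $(L_j)_{j\ge1}$ of nonnegative nondecreasing functions is \emph{admissible} for $F$ if, with $L_0=0$, the functions $F_j+L_{j-1}-\tau L_j$ are nondecreasing in $j$. Equivalently,
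\begin{equation}\label{adm}
(1+\tau)L_j\ge F_j-F_{j+1}+L_{j-1}+\tau L_{j+1},\qquad j\ge1 .
\end{equation}

\begin{lemma}\label{lip}
Every input has a least admissible family $\Lambda(F)$, and $\Lambda_k(F)\le2\|F\|_k$. The functional
\[
Y_k(F)=F_k(T)+\Lambda_{k-1}(F)(T)-\tau\Lambda_k(F)(T)
\]
is positively homogeneous and satisfies
\begin{equation}\label{lipbound}
|Y_k(F)-Y_k(F')|\le5\|F-F'\|_k .
\end{equation}
If $\tau=0$, then $Y_k(F)=G_k(T)$.
\end{lemma}

\begin{proof}
For $j\ge2$, the function $\Gamma_j(t)=G_j(t)-F_j(t)=\sup_{s\le t}(G_{j-1}(s)-F_j(s))$ is nonnegative, nondecreasing and at most $2[F]_j$. Put $L_j=\sum_{i\ge0}\tau^i\Gamma_{j+1+i}$ for $j\ge1$. Then $F_j+L_{j-1}-\tau L_j$ equals $G_j$ for $j\ge2$, and is at most $F_1=G_1$ for $j=1$. Since $G_j\le G_{j+1}$, the family $L$ is admissible, and $L_k\le2\|F\|_k$. By \eqref{adm}, the pointwise infimum $\Lambda(F)$ of all admissible families is admissible.

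Homogeneity is clear. The sum of admissible families for two inputs is admissible for the sum of the inputs. Thus $\Lambda(F)\le\Lambda(F')+\Lambda(F-F')$, and by symmetry $|\Lambda_j(F)-\Lambda_j(F')|\le2\|F-F'\|_j$. Together with \eqref{crude} this gives \eqref{lipbound}.

Let $\tau=0$. For any admissible $L$, the functions $z_j=F_j+L_{j-1}$ satisfy $z_j(t)\ge z_{j-1}(s)+F_j(t)-F_j(s)$ for $s\le t$ and $j\ge2$. So $z_j\ge G_j$ by induction, and the family constructed above gives equality.
\end{proof}

\begin{lemma}\label{approx}
Let $F$ be an input. Let $P_j$ be continuous and nondecreasing, with $P_0\equiv0$, $P_j(0)=0$ and $\sup_jP_j(T)<\infty$. Put $z_j=F_j+P_{j-1}-\tau P_j$. Suppose that $z_{j+1}-z_j\ge-2$ everywhere, and that $z_{j+1}-z_j\le2$ almost everywhere for the measure $dP_j$. Then
\[
|P_j-\Lambda_j(F)|\le\frac{2j}{1-\tau},\qquad |z_j(T)-Y_j(F)|\le\frac{4j}{1-\tau}.
\]
\end{lemma}

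\begin{proof}
The family $P_j+2j/(1-\tau)$ satisfies \eqref{adm}, so it dominates $\Lambda=\Lambda(F)$. For the other direction let $D_j=\sup_t(P_j(t)-\Lambda_j(t))^+$, with $D_0=0$. At a time $s$ when $z_{j+1}-z_j\le2$, inequality \eqref{adm} for $\Lambda$ gives
\[
(1+\tau)(P_j(s)-\Lambda_j(s))\le2+D_{j-1}+\tau D_{j+1}.
\]
If $P_j(t)>0$, then $P_j(t)$ is the supremum of $P_j(s)$ over such times $s\le t$. As $\Lambda_j$ is nondecreasing, it follows that $(1+\tau)D_j\le2+D_{j-1}+\tau D_{j+1}$. In other words,
\[
D_j-D_{j-1}\le2+\tau(D_{j+1}-D_j).
\]
The $D_j$ are bounded, so iteration gives $D_j-D_{j-1}\le2/(1-\tau)$. This proves the first bound, and the second follows from it.
\end{proof}

Let $B=(B_j)_{j\ge1}$ be independent standard Brownian motions. By \eqref{crude}, $B$ is almost surely an input. Let $\cY_k^\tau$ denote $Y_k(B)$ for $T=1$. For general $T$, scaling shows that $Y_k(B)$ has the law of $\sqrt T\,\cY_k^\tau$.

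\medskip
\noindent{\bf The coupling.}
The next lemma holds for all $k\le T$, which is what makes Theorem~\ref{curv} accessible.

\begin{lemma}\label{couple}
For integers $1\le k\le T$, the circuit can be coupled with a copy of $\cY^\tau_k$ so that
\[
\EE\bigl|y_k(T)-\sigma\sqrt T\,\cY_k^\tau\bigr|\le Ck^{3/4}T^{1/4}\log(eT/k).
\]
\end{lemma}

\begin{proof}
Put $\beta=T/k$ and $\ell=\log(e\beta)$, and interpolate all discrete time processes linearly. The function $P_j$ increases on $[t,t+1]$ only if $y_j(t)=y_{j+1}(t)$, and then $y_{j+1}-y_j\le2$ on that interval. By \eqref{lags} and \eqref{decomp}, Lemma~\ref{approx} applies with $F=M$ and $z_j=y_j-y_j(0)$. Hence
\begin{equation}\label{yM}
|y_j(T)-Y_j(M)|\le Cj,\qquad j\ge1 .
\end{equation}

For the rest of the proof let $j\ge k$. For an input that is linear between integers, the supremum defining $[\,\cdot\,]_j$ is attained on a path with integer $t_i$. The number of such paths is at most $\binom{T+j}{j}\le(2e\beta)^j\le e^{2j\ell}$. We will use repeatedly the inequality
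\begin{equation}\label{max}
\EE\max_aX_a\le\log\sum_a\EE e^{X_a}.
\end{equation}
For a fixed integer path, $M(\pi)$ is a sum of $T$ martingale differences. Hoeffding's lemma gives $\EE e^{\mu M(\pi)}\le e^{\mu^2T/2}$ for all real $\mu$. By \eqref{max}, $\EE[M]_j\le C\sqrt{jT\ell}\le Cj\sqrt{\beta\ell}$. Summing a geometric series and using \eqref{lipbound} and \eqref{yM}, we obtain
\begin{equation}\label{apriori}
\EE[M]_j+\EE|y_j(T)|\le Cj\sqrt{\beta\ell}.
\end{equation}

We next show that no path meets many collisions. Let $I_i(t)$ be the number of times $s<t$ at which particle $i$ is not alone in its gate. By Lemma~\ref{push}, $\Delta I_i\le C(\Delta P_{i-1}+\Delta P_i)$. Since $\sup_iP_i(T)\le CT$, equation \eqref{decomp} can be solved for the $P_i$:
\[
P_{i-1}=\sum_{l\ge0}\tau^l\bigl(y_{i+l}-y_{i+l}(0)-M_{i+l}\bigr),\qquad i\ge1 .
\]
Thus $P_{i-1}+P_i$ is given by the same series with $\tau^l$ replaced by coefficients in $[0,C\tau^l]$. For a path with $j$ rows, the ordering of the lags gives
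\[
\sum_{i=1}^j\bigl(y_{i+l}(t_i)-y_{i+l}(t_{i-1})\bigr)\le y_{j+l}(T)-y_{1+l}(0).
\]
The corresponding sum for $M_{i+l}$ is at most $[M]_{j+l}$ in absolute value. Therefore
\[
[I]_j\le C\sum_{l\ge0}\tau^l\bigl(|y_{j+l}(T)|+l+1+[M]_{j+l}\bigr),
\]
and \eqref{apriori} yields
\begin{equation}\label{contact}
\EE[I]_j\le Cj\sqrt{\beta\ell}.
\end{equation}

Now we replace the martingales by independent walks. Let $\tilde\eta_i(t)=\eta_i(t)$ if particle $i$ is alone in its gate at time $t$. Otherwise let $\tilde\eta_i(t)$ be a new independent Bernoulli$(p)$ variable, which we include in $\cF_{t+1}$. Lone particles use distinct gates. So, given $\cF_t$, the variables $\tilde\eta_i(t)$, $i\ge1$, are independent Bernoulli$(p)$ variables. Consequently
\[
R_i(t)=\sum_{s<t}2(\tilde\eta_i(s)-p),\qquad i\ge1,
\]
are independent random walks whose steps have mean zero and variance $\sigma^2$.

An increment of $M_i-R_i$ vanishes when $\Delta I_i=0$. Otherwise it is conditionally centered and confined to an interval of length $4$. By Hoeffding's lemma, for every integer path and every $\mu>0$,
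\[
\EE\exp\bigl(\pm\mu(M-R)(\pi)-2\mu^2I(\pi)\bigr)\le1 .
\]
Then \eqref{max} gives $\EE[M-R]_j\le3j\ell/\mu+2\mu\,\EE[I]_j$. With $\mu=(\ell/\beta)^{1/4}$ and \eqref{contact},
\begin{equation}\label{MR}
\EE[M-R]_j\le Cj\beta^{1/4}\ell^{3/4}.
\end{equation}

It remains to embed the walks in Brownian motions. Let $b=\lceil\beta\rceil$, and consider first one Brownian motion $B_*$. Put $\theta_0=0$, and let $\theta_{n+1}$ be the first time after $\theta_n$ at which $\sigma(B_*-B_*(\theta_n))$ leaves $(-2p,2-2p)$. This is the Skorohod embedding: $R_*(n)=\sigma B_*(\theta_n)$ has the law of $R_1$. The increments of $\theta_n$ are independent and identically distributed, with mean one and a finite exponential moment. For $u\ge1$, Doob's inequality applied to $\exp(\pm c(\theta_n-n)/\sqrt b)$ gives
\[
\PP\Bigl(\max_{n\le b}|\theta_n-n|>u\sqrt b\Bigr)\le Ce^{-cu}.
\]
The reflection principle and a union bound over the integers $n$ give
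\[
\PP\Bigl(\max_{n\le b}\ \sup_{t\ge0,\ |t-n|\le u\sqrt b}|B_*(t)-B_*(n)|>ub^{1/4}\Bigr)\le Cbe^{-u/2}.
\]
Outside these two events, $\delta=\sup_{t\le b}|R_*(t)-\sigma B_*(t)|$ is at most $4ub^{1/4}$. Hence
\begin{equation}\label{block}
\EE\exp(c\,\delta/b^{1/4})\le Cb .
\end{equation}

Cover $[0,T]$ by at most $k$ consecutive blocks of length $b$. A \emph{cell} is a pair consisting of a row and a block. Given $R$, sample a Brownian path of duration $b$ in each cell, independently, from the conditional law of $B_*|_{[0,b]}$ given that $R_*|_{[0,b]}$ equals the increment of the walk in that cell. Concatenation along rows produces independent Brownian motions $B_i$. The errors in the cells are independent copies of $\delta$.

A path with $j$ rows stays in one of at most $2^{j+k}$ monotone chains of cells, each with at most $j+k$ members. Its weight for $R-\sigma B$ is bounded in absolute value by twice the sum of the errors along the chain. By \eqref{max} and \eqref{block},
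\begin{equation}\label{RB}
\EE[R-\sigma B]_j\le Cb^{1/4}(j+k)\log(2b)\le Cj\beta^{1/4}\ell .
\end{equation}
Equations \eqref{MR} and \eqref{RB} give $\EE\|M-\sigma B\|_k\le Ck\beta^{1/4}\ell$. The lemma follows from \eqref{yM} and \eqref{lipbound}.
\end{proof}

\medskip
\noindent{\bf The Brownian system.}
For $\tau=0$, Lemma~\ref{lip} shows that $\cY_k^0$ is the Brownian last passage time. By the theorem of Baryshnikov \cite{Baryshnikov} and Gravner, Tracy and Widom \cite{GTW}, it has the law of $\xi_{\max}(k)$.

For $\tau>0$ we use the ASEP with particles $X_1>X_2>\cdots$ started from $X_j(0)=-j$. Each particle attempts right jumps at rate $1$ and left jumps at rate $\tau$, and jumps to occupied sites are suppressed. Let $h_\tau(x,T)$ be the number of particles at sites $\ge x$ at time $T$.

\begin{theorem}[Borodin and Olshanski \cite{BO}]\label{BOthm}
For each integer $x\ge0$ and each $u>0$ there is a random subset $Z$ of $\{0,1,2,\dots\}$, a discrete Laguerre ensemble whose law depends only on $x$ and $u$, with the following property. For all $\tau\in(0,1)$ and $\zeta>0$, if $h=h_\tau(x,u/(1-\tau))$, then
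\[
\EE\prod_{i\ge0}\frac1{1+\zeta\tau^{h+i}}=\EE\prod_{z\in Z}\frac1{1+\zeta\tau^z}.
\]
\end{theorem}

\begin{lemma}\label{brown}
Let $\hat\cY_k=\sqrt{(1+\tau)/(1-\tau)}\;\cY_k^\tau$. Then $k^{1/6}(\hat\cY_k-2\sqrt k)\Longrightarrow F_{GUE}$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Put $\bar y_j(t)=(1-\tau)t-X_j(t)-j$. We first show that, for fixed $k$ and fixed $\tau\in[0,1)$,
\begin{equation}\label{asep}
\frac{\bar y_k(T)}{\sqrt{(1+\tau)T}}\Longrightarrow\cY_k^\tau\qquad\text{as }T\to\infty .
\end{equation}
Let $\bar P_j(t)$ be the time spent up to $t$ with $X_j=X_{j+1}+1$, and let $\bar P_0=0$. The jump rates show that
\[
\bar M_j=\bar y_j-\bar P_{j-1}+\tau\bar P_j
\]
is a martingale, with predictable quadratic variation at most $(1+\tau)t$. The $\bar y_j$ are ordered, and $\bar P_j$ increases only when $\bar y_j=\bar y_{j+1}$. Thus Lemma~\ref{approx} applies, and $|\bar y_k(T)-Y_k(\bar M)|\le Ck$. For $T\ge1$, Doob's inequality and \eqref{crude} give $\EE\|\bar M\|_j\le Cj\sqrt T$. Lemmas~\ref{lip} and~\ref{approx} then give $\EE\bar P_j(T)\le Cj\sqrt T$.

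Let $\bar R_j(t)$ be $(1-\tau)t$ minus the net displacement that particle $j$ has attempted by time $t$. These are independent centered walks of variance $(1+\tau)t$. The martingale $\bar M_j-\bar R_j$ comes from the suppressed jumps, and its predictable quadratic variation is $\bar P_{j-1}+\tau\bar P_j$. Therefore
\[
\EE\sup_{t\le T}|\bar M_j-\bar R_j|\le C\sqrt j\,T^{1/4}.
\]
By Donsker's theorem and uniform integrability, the $\bar R_j$ can be coupled to independent Brownian motions so that $\EE\sup_{t\le T}|\bar R_j-\sqrt{1+\tau}\,B_j|=o(\sqrt T)$, with the same bound for all $j$. By \eqref{crude}, $\EE\|\bar M-\sqrt{1+\tau}\,B\|_k=o(\sqrt T)$. Now \eqref{lipbound} proves \eqref{asep}.

Next we compare $\tau>0$ with $\tau=0$. For any set $Z'$ of nonnegative integers, any real $n$ and any $r>0$,
\begin{equation}\label{prod}
\one\{\min Z'\ge n+r\}-\frac{\tau^r}{1-\tau}\le\prod_{z\in Z'}\frac1{1+\tau^{z-n}}\le\one\{\min Z'>n-r\}+\tau^r .
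\end{equation}
This applies to both sides of Theorem~\ref{BOthm} with $\zeta=\tau^{-n}$, the left side corresponding to $Z'=\{h,h+1,\dots\}$.

Take first $n=k-\frac12$ and $r=\frac12$, and let $\tau\to0$ with $x$ and $u$ fixed. The number of particles that have moved by a given time is dominated by a Poisson variable. So the probability that a left jump occurs tends to zero, and $h$ converges in law to $h_0(x,u)$. It follows that $\PP(\min Z\ge k)=\PP(h_0(x,u)\ge k)$ for all $k$.

Now fix $\tau\in(0,1)$, take integers $k>2r>0$, and use \eqref{prod} with $n=k\pm r$. This gives
\[
\PP\bigl(h_0(x,u)\ge k+2r\bigr)-C\tau^r\le\PP\Bigl(h_\tau\bigl(x,\tfrac u{1-\tau}\bigr)\ge k\Bigr)\le\PP\bigl(h_0(x,u)\ge k-2r\bigr)+C\tau^r .
\]
The event in the middle is $\{\bar y_k(u/(1-\tau))\le u-x-k\}$, and the outer events have the same form with $\tau=0$. Put $x=\lceil u-w\sqrt u\rceil$ and let $u\to\infty$. By \eqref{asep},
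\[
\PP\bigl(\xi_{\max}(k+2r)\le w\bigr)-C\tau^r\le\PP(\hat\cY_k\le w)\le\PP\bigl(\xi_{\max}(k-2r)\le w\bigr)+C\tau^r .
\]
This holds for all but countably many $w$, and hence for all $w$ by right continuity. Choose $r=\lfloor k^{1/4}\rfloor$. Then $\sqrt{k\pm2r}-\sqrt k=o(k^{-1/6})$, and \eqref{gue} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a real $w$ and let $k=\lceil\kappa-w\kappa^{1/3}\rceil$. By \eqref{window}, $k\to\infty$ and $k=O(t^{2\alpha-1})$, where $2\alpha-1<\frac3{11}$. For $\tau=1/q$ we have $\sigma\cY_k^\tau=\gamma\hat\cY_k$. Lemma~\ref{couple} therefore gives
\[
k^{1/6}\,\EE\Bigl|\frac{y_k(t)}{\gamma\sqrt t}-\hat\cY_k\Bigr|\le Ck^{11/12}t^{-1/4}\log(et)\longrightarrow0 .
\]
By Lemma~\ref{brown}, $k^{1/6}\bigl(y_k(t)/(\gamma\sqrt t)-2\sqrt k\bigr)\Longrightarrow F_{GUE}$. Since $v_Bt-x=2\gamma\sqrt{\kappa t}$,
\[
k^{1/6}\Bigl(\frac{v_Bt-x\pm1}{\gamma\sqrt t}-2\sqrt k\Bigr)\longrightarrow w .
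\]
The function $F_{GUE}$ is continuous, so \eqref{invert} yields
\[
\PP\Bigl(\frac{\kappa-N(x,t)}{\kappa^{1/3}}\le w\Bigr)=\PP(N(x,t)\ge k)\longrightarrow F_{GUE}(w).\qedhere
\]
\end{proof}

The law of the gates entered only through Lemma~\ref{push}. The theorem therefore holds, with the same $v_B$ and $\gamma$, for any gate distribution with two properties: $Au$ is uniform among nonzero vectors for each $u\ne0$, and $\PP(Au\in V_x,\,Au'\notin V_x)>0$ for linearly independent $u,u'$. At a fixed velocity $k$ is of order $t$. The error in Lemma~\ref{couple} is then of order $t$ as well, so the method gives no information on fluctuations in that case.

\begin{proof}[Proof of Corollary~\ref{ent}]
Restrict a stabilizer state to a set of $n$ qudits, and suppose that the stabilizers supported in that set form a space of dimension $d$. The restricted state is proportional to a projection of rank $q^{n-d}$, so all of its entropies equal $n-d$ (see e.g.\ \cite{Fattal}).

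For $S^{op}$, the stabilizers are indexed by the Pauli strings $w$ of the chain. The stabilizer with index $w$ has the support of $w$ on the twins and acts as $\Phi_tw$ on the original sites. Those supported in the chosen set form the kernel of $\Pi_{>x}\Phi_t$ on $\bigoplus_{-L\le z\le0}V_z$. Strings on sites $\le x-t$ lie in this kernel, and strings on sites in $(x-t,0]$ do not reach the ends of the chain. Hence the rank of this map is the number $N(x,t)$ of Theorem~\ref{main} for $W=V_{\le0}$. So $n=2(L+1)+x$ and $d=2(L+1)-N(x,t)$.

For $S^{st}$, let $W_z$ be the line spanned by the Pauli operator that stabilizes $|0\rangle$. In the same way, $n=L+1+x$ and $d=L+1-N(x,t)$.

In both cases
\begin{equation}\label{SN}
S(x,t)=x+N(x,t),
\end{equation}
and Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curv}]
Let $W=V_{\le0}$. Take $t_1\le t$ and an integer $z\equiv t_1\pmod2$. Write $\Phi_t=\Psi\Phi_{t_1}$, and insert $\Pi_{>z}+(1-\Pi_{>z})$ between the two factors. Subadditivity of the rank gives
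\[
N(x,t)\le N(z,t_1)+N'(x-z,t-t_1),
\]
where $N'$ is a copy of $N$ that depends only on the layers after time $t_1$.

Fix $v$ and $t_0$. Iterate this inequality at the times $it_0$, using points $z_i\equiv it_0\pmod 2$ with $|z_i-ivt_0|\le1$. Since $N$ is $2$-Lipschitz in $x$ and $N(x,t)\le2(t-x)^+$,
\[
N(\lfloor vt\rfloor,t)\le\sum_{i=1}^{\lfloor t/t_0\rfloor}(N_i+6)+C(1+|v|)t_0 ,
\]
where the $N_i$ are independent copies of $N(\lfloor vt_0\rfloor,t_0)$. Let $\cN(v)=\liminf_tt^{-1}\EE N(\lfloor vt\rfloor,t)$. Apply the law of large numbers, and then let $t_0\to\infty$ along a sequence realizing this limit inferior. We obtain $\EE(t^{-1}N(\lfloor vt\rfloor,t)-\cN(v))^+\to0$. By the definition of $\cN(v)$, this forces convergence in $L^1$. By \eqref{SN}, the limit \eqref{tension} exists and $\cE(v)=v+\cN(v)$.

Fix $\rho\in(0,\frac12)$ and let $k=\lceil\rho t\rceil$. By Lemma~\ref{brown}, $\sigma\cY_k^\tau/\sqrt t\to2\gamma\sqrt\rho$ in probability. Lemma~\ref{couple} and Markov's inequality show that for all large $t$, with probability at least $\frac12$,
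\[
\bigl|t^{-1}y_k(t)-2\gamma\sqrt\rho\bigr|\le C_0\rho^{3/4}\log(1/\rho),
\]
where $C_0$ depends only on $q$. Put $\epsilon=v_B-v$. By \eqref{invert} and the convergence just proved,
\begin{align*}
\cN(v)\ge\rho&\qquad\text{if }\ 2\gamma\sqrt\rho+C_0\rho^{3/4}\log(1/\rho)<\epsilon,\\
\cN(v)\le\rho&\qquad\text{if }\ 2\gamma\sqrt\rho-C_0\rho^{3/4}\log(1/\rho)>\epsilon .
\end{align*}
For a large constant $C_1$ and all small $\epsilon>0$, these two conditions are met by the two choices $2\gamma\sqrt\rho=\epsilon\bigl(1\mp C_1\sqrt\epsilon\log(1/\epsilon)\bigr)$. Hence
\[
\cN(v)=\frac{\epsilon^2}{4\gamma^2}+O\bigl(\epsilon^{5/2}\log(1/\epsilon)\bigr).
\]
Finally, $\cN$ is nonnegative and nonincreasing. It therefore vanishes for $v\ge v_B$ and is positive for $v<v_B$.
\end{proof}

\end{document}
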